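# On the Capacity of the Compound Broadcast Channel: Block Expansion and Uncomputability

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work concerns the two-user compound broadcast channel (BC). Benammar, Piantanida and Shamai derived an "Interference Decoding" (ID) inner bound for this model and proved it tight for a class of channels. We first improve that bound. For every $\ell$, there are channels on which ID over blocks of $\ell+1$ letters gains any prescribed number of bits per use over the ID, multiple description and Marton bounds on all shorter blocks. We then show that no computable bound can complete this improvement. Membership in the capacity region is undecidable, and no algorithm approximates the sum capacity within a computable error of order $o(\log|\mathcal X|)$. Both results hold for any number of channel states, including one. In particular, the capacity region of the ordinary two-receiver discrete memoryless BC is not computable from its transition probabilities.

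## I. Introduction

In the BC introduced by Cover [2], one encoder sends messages to two receivers. In the compound BC, the same code must work for every channel in a finite list. Benammar, Piantanida and Shamai [1, Theorem 2] obtained an inner bound $\mathcal R_{\rm ID}$ by letting each receiver choose whether to decode the interference. This bound contains the worst-case form of Marton's region [3], and it gives the capacity region of a class of compound channels with erasure and symmetric components.

The natural goal is a region that is tight for every compound BC and can be evaluated from the transition probabilities. We prove that no such region exists.

### A. Related Work

Marton's region is computable because its auxiliary alphabets can be bounded [4]. Huang, Liu and Liu [5] recently showed that its two-letter extension can be strictly larger. Their proof starts from a numerically certified gap of order $10^{-6}$. Salek and Smith [6] gave an exact single-letter formula for the two-receiver BC, with a stationarity condition and unbounded auxiliary alphabets. They left open whether an effective bound on the encoder's auxiliary alphabet makes the formula computable. These two papers are the closest to ours.

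Undecidability is known for network coding [7] and for the closure of the entropic cone [8]. Wydaeghe [9] proved uncomputability for Gaussian networks. He also reviews recent results, by Peng and others, for discrete relay and interference channels. Those networks all have several transmitting nodes, whereas the encoder of a BC can correlate all of its signals. We know of no earlier uncomputability result for the classical memoryless BC.

Our source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick [10], [11], which was also used for quantum capacity in [12]. We borrow four further ideas:

- copying questions between rounds of a repeated game, from Feige [13];
- random coefficients that defeat precoding, as in aligned image arguments [14];
- incident point–line pairs, familiar from the study of common information [15];
- the Friedgut–Kalai–Naor (FKN) theorem [16].

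### B. Our Contribution

We build a BC from a two-player game about points and lines in affine planes of different sizes. The main step is a rigidity result for many rounds of this game. In a nearly optimal strategy, almost every answer of the first player is either known to the second player or controlled by one question from the same plane. Good codes therefore contain permutations of the channel uses, and the input alphabet can test relations among these permutations.

Section II defines the model, and Section III states the results. Section IV constructs the channels and proves the theorems. Section V concludes. The longer proofs are in the appendices.

*Notations.* Logarithms are in base two, and $[n]=\{1,\dots,n\}$. A *copy of $z$ given $C$* is a variable with the same conditional law as $z$ given $C$, conditionally independent of all earlier variables given $C$.

## II. Problem Definition

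### A. Definition of the Compound BC

A compound BC is a list $W=(W_1,\dots,W_N)$ of memoryless channels from a finite set $\mathcal X$ to a finite set $\mathcal Y\times\mathcal Z$. A rate pair is achievable if a sequence of codes has vanishing average error on every channel of the list. We set the common rate to zero, and write $\mathcal C(W)$ for the capacity region and $C_{\rm sum}(W)$ for its largest sum rate. An algorithm receives $W$ as a table of rational numbers.

All our examples have $N=1$. Listing the same channel $N$ times changes neither the capacity nor the bounds below, so the results hold for every fixed $N$.

### B. Block Expansion of the ID Inner Bound

Let $\mathcal R^{(n)}_{\rm ID}(W)$ be the closure of $\frac1n\mathcal R_{\rm ID}(W^{\otimes n})$. It is achievable by [1, Theorem 2], and $n=1$ is the bound of [1]. For $N=1$ and any $(U,V)-X^n-(Y^n,Z^n)$, it contains the pair

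$$\tfrac1n\big(I(U;Y^n)-I(U;V),\ I(V;Z^n)\big)\tag{1}$$

whenever both coordinates are positive. Define the $n$-letter Marton sum rate

$$M_n(W)=\tfrac1n\max\Big[\min\{I(Q;Y^n),I(Q;Z^n)\}+I(U;Y^n|Q)+I(V;Z^n|Q)-I(U;V|Q)\Big],\tag{2}$$

where $(Q,U,V)-X^n-(Y^n,Z^n)$. We use three known facts.

1. When all states coincide, every sum rate in $\mathcal R^{(n)}_{\rm ID}$ is at most $M_n$ [1, Sec. III-A]. The same holds for the multiple description bound of [1, Sec. IV-A], by taking $U=(U_0,U_1)$.
2. $C_{\rm sum}=\sup_nM_n$. Achievability is [3]. For the converse, take $Q$ constant, let $U,V$ be the messages and apply Fano's inequality.
3. $M_n(W)$ is computable to any accuracy from $n$ and $W$ [4].

## III. Block Expansion in the Compound Broadcast Channel

### A. Every Additional Letter Can Enlarge the ID Inner Bound

**Theorem 1 (Strict hierarchy).** *For every integer $\ell\ge1$ and every $\gamma>0$, there are a rational BC $W$ and a pair $(r_1,r_2)\in\mathcal R_{\rm ID}^{(\ell+1)}(W)$ such that*

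$$r_1+r_2\ \ge\ \max_{n\le\ell}M_n(W)+\gamma .$$

The proof is analytic and does not use [10], [11].

### B. No Computable Bound Is Tight

**Theorem 2 (Uncomputability).** *Fix $N\ge1$.*

*(i) No algorithm decides, given a rational compound BC $W$ with $N$ states and integers $r_1,r_2$, whether $(r_1,r_2)\in\mathcal C(W)$.*

*(ii) Let $e:\mathbb N\to\mathbb N$ be computable, with $e(x)=o(\log x)$. No algorithm returns, for every such $W$, a rational number within $e(|\mathcal X|)$ of $C_{\rm sum}(W)$.*

The order in (ii) is best possible, since $0\le C_{\rm sum}\le\log|\mathcal X|$.

**Corollary 1.** *Let $e$ be as in Theorem 2. Every inner or outer bound whose sum rate is computable from $W$ differs from $C_{\rm sum}$ by more than $e(|\mathcal X|)$ on some channel. In particular, for every computable choice of block length $n(W)$, some $W$ has $C_{\rm sum}(W)>M_{n(W)}(W)+e(|\mathcal X|)$.*

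*Proof.* Otherwise, evaluating the bound within one bit contradicts Theorem 2(ii) for the function $e+1$. ∎

**Remark 1 (Single-letter formulas).** The corollary covers any maximum of a finite mutual information expression over auxiliary variables with computably bounded alphabets. It also shows that the effective cardinality bound sought in [6] does not exist.

## IV. A Class of Broadcast Channels That Test Permutations

### A. Preliminaries on Tests and Circuits

A *test* consists of finitely many generators, a finite nonempty set $K$ of nonempty words in the generators and their inverses, and a nonempty family $\mathcal D$ of subsets of $K$. An *action on $[n]$* assigns a permutation of $[n]$ to each generator. A point $x$ *passes* if $\{\omega\in K:\omega\text{ fixes }x\}\in\mathcal D$.

**Theorem 3 ([10, Theorems 7.3–7.4], [11, Theorem 2.31]).** *From a Turing machine one can compute a test with the following properties. If the machine halts, some finite action passes at every point. If it does not halt, there is $\eta>0$ such that, for every $n$, every action on $[n]$ fails at no fewer than $\eta n$ points.*

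To obtain this form from a subgroup test, let $\mathcal D$ consist of the patterns that satisfy all challenges of positive probability. If there are none, substitute any test that always fails.

A *circuit system* has types $1,\dots,d$, a finite nonempty label set $\Lambda$, and a finite nonempty set $\mathscr C$ of *circuits*

$$c=(m_1,\dots,m_h;\Lambda_0,\dots,\Lambda_{h-1}),\qquad m_1<\dots<m_h,\quad\Lambda_r\subseteq\Lambda .$$

The *links* of $c$ are the arcs $m_r\to m_{r+1}$. Let $q$ be the total number of links. We require:

**(U)** In the directed multigraph formed by all links, the links of each circuit are the only directed path from its first type to its last type.

An *assignment on $[n]$* consists of permutations $\rho_1,\dots,\rho_d$ and labels $\lambda(x)\in\Lambda$. Given $c$ and $x$, put $x_0=x$ and $x_r=\rho_{m_r}(x_{r-1})$. The circuit *holds at $x$* if $\lambda(x)\notin\Lambda_0$, or if

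$$x_h=x\quad\text{and}\quad\lambda(x_r)\in\Lambda_r\ \text{ for }1\le r<h .$$

Let $v_n$ be the least number, over all assignments on $[n]$, of pairs $(c,x)$ such that $c$ does not hold at $x$.

**Lemma 1 (From tests to circuits).** *From a test one can compute a circuit system and a constant $L$ such that, for every $n$:*

*(i) if some action on $[n]$ passes everywhere, then $v_n=0$;*

*(ii) some action on $[n]$ fails at no more than $Lv_n$ points.*

*Proof.* See Appendix B. ∎

### B. The Game and the Channel

Fix a circuit system and an integer $k\ge1$. Put

$$D=\max\{d,|\mathscr C|\},\qquad w_m=(D+m)k^2,\qquad\bar w=\sum_{m=1}^dw_m .$$

*Points* and *lines* of type $m$ are pairs of elements of $\mathbb F_{2^{w_m}}$. The point $(t,y)$ lies on the line $(u,v)$ if $y=ut+v$. Each line has $2^{w_m}$ points, one for each abscissa $t$, and each point lies on $2^{w_m}$ lines. Two distinct points lie on at most one common line, and two distinct lines share at most one point.

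Read the abscissa as a bit string, and reserve in it disjoint $k$-bit *fields* $\chi_c$, one for each circuit $c$.

In one round of the game, Alice receives points $a=(a_m)_{m\le d}$, one of each type. She answers with points $\hat a=(\hat a_m)$ and a label $\lambda$. Bob receives lines $b=(b_m)$ and answers with lines $\hat b=(\hat b_m)$. They win if the following conditions hold.

- **(W1)** For every $m$, $a_m$ lies on $\hat b_m$ and $\hat a_m$ lies on $b_m$.
- **(W2)** For every circuit $c$ and $1\le r<h$, the field $\chi_c(a_{m_{r+1}})$ equals $\chi_c(\hat a_{m_r})$ if $\lambda\in\Lambda_r$, and equals $0$ otherwise.
- **(W3)** For every circuit $c$ with $\lambda\in\Lambda_0$, $\chi_c(a_{m_1})=\chi_c(\hat a_{m_h})$.

Write $A=(a,\hat a,\lambda)$ and $B=(b,\hat b)$. Winning pairs $(A,B)$ exist, for instance with all points and lines equal to $(0,0)$. Choose $s$ large enough to identify the values of $A$, and those of $B$, with distinct elements of $\mathbb F_{2^s}$.

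The channel $W_k$ has input $X=(A,B,p_1,p_2)$, where $(A,B)$ is winning and $p_1,p_2\in\mathbb F_{2^s}$. Its outputs are

$$Y=(a,\ F_1,\ p_1+F_1A),\qquad Z=(b,\ F_2,\ p_2+F_2B),\tag{3}$$

where $F_1,F_2$ are independent and uniform on $\mathbb F_{2^s}$, drawn afresh at each use. The target rates are

$$r_1=s+\bar w-kq,\qquad r_2=s+2\bar w .\tag{4}$$

From now on $a,\hat a,b,\hat b,A,B$ denote sequences over $n$ rounds. Their points and lines are indexed by $\mathcal I=[n]\times[d]$. The index $i=(x,m)$ has type $m$ and weight $w_i=w_m$. A *strategy* makes $A$ a function of $a$ and $B$ a function of $b$. A pair $(a,b)$ is *winning* for the strategy if all $n$ rounds are won.

### C. Achievable Rates

**Proposition 1.** *If $v_n=0$, then $(r_1,r_2)\in\mathcal R^{(n)}_{\rm ID}(W_k)$ for every $k$.*

*Proof.* Take an assignment in which every circuit holds everywhere. Alice uses its labels, and the players copy their questions:

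$$\hat a_{(\rho_m(x),m)}=a_{(x,m)},\qquad\hat b_{(x,m)}=b_{(\rho_m(x),m)} .$$

Fix $b$. The two conditions in (W1) coincide. They leave the abscissae of $a$ free and determine the ordinates. Taken in increasing order of type, the conditions (W2) fix $nq$ distinct fields. Condition (W3) then holds automatically, because the field $\chi_c$ is copied around a closed path.

Hence every $b$ has exactly $2^{n(\bar w-kq)}$ winning partners. Let $(a,b)$ be uniform on the winning pairs, and let $p_1^n,p_2^n$ be independent and uniform. For $U=(a,p_1^n)$ and $V=(b,p_2^n)$,

$$I(U;Y^n)=H(a)+ns,\qquad I(V;Z^n)=H(b)+ns,\qquad I(U;V)=I(a;b).$$

Since $H(a|b)=n(\bar w-kq)$ and $H(b)=2n\bar w$, the pair (1) equals (4). ∎

### D. An Upper Bound at Each Block Length

For $0<\theta<1$, define

$$\Phi_n(\theta)=\max\big[(1-\theta)H(a|b)+\theta H(b|a)\big],$$

where the maximum is over strategies and over laws supported on their winning pairs.

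**Proposition 2 (From the channel to the game).** $\ M_n(W_k)\le2s+2\bar w+2+\Phi_n(\theta)/n$.

*Proof.* See Appendix C. ∎

By (W1), both $H(a|b)$ and $H(b|a)$ are at most $n\bar w$. The next lemma describes the strategies that nearly attain both bounds.

**Lemma 2 (Rigidity).** *Let $\hat a$ be a function of $a$ and $\hat b$ a function of $b$. Suppose that (W1) holds almost surely in every round, and that*

$$\min\{H(a|b),H(b|a)\}\ge n\bar w-\kappa nk .$$

*Then there is a type-preserving partial injection $\pi:\mathcal I\to\mathcal I$, depending only on $b$, with the following property. Let $R\subseteq\mathcal I$ be any set determined by $b$. Let $a^R$ be a copy of $a$ given $b$ and $(a_i)_{i\notin R}$, and let $\hat a^R$ be its answer. Then*

$$\mathbb E\,\big|\{j\notin\pi^{-1}(R):\hat a_j\ne\hat a^R_j\}\big|=O(n/k),\tag{5}$$

*with a constant depending only on $D$ and $\kappa$.*

*Proof.* See Appendix D. ∎

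Thus, on average, the answer $\hat a_j$ changes only when the question $a_{\pi(j)}$ is resampled. Each link then costs $k$ bits of $H(a|b)$, and circuits that fail to close cost more.

**Proposition 3.** *With a constant depending only on the circuit system and $\theta$,*

$$\Phi_n(\theta)\le n\bar w-(1-\theta)k\Big(nq+\frac{v_n}{4|\mathscr C|}\Big)+O(n).$$

*Proof.* See Appendix E. ∎

**Corollary 2.** *For every circuit system and $\eta>0$, there are $\delta>0$ and $k_0$ such that, for all $k\ge k_0$ and all $n$ with $v_n\ge\eta n$,*

$$M_n(W_k)\le r_1+r_2-\delta k .$$

*Proof.* Propositions 2 and 3 give

$$M_n(W_k)\le r_1+r_2+\theta kq-(1-\theta)\frac{k\eta}{4|\mathscr C|}+O(1).$$

Choose $\theta\le\frac12$ with $\theta q\le\eta/(16|\mathscr C|)$, and take $\delta=\eta/(32|\mathscr C|)$. ∎

### E. Proofs of the Main Theorems

*Proof of Theorem 1.* Take one generator $g$, with $K=\{g,g^2,\dots,g^{\ell+1}\}$ and $\mathcal D=\{\{g^{\ell+1}\}\}$. A point passes exactly when its cycle has length $\ell+1$. By Lemma 1, $v_{\ell+1}=0$, while $v_n\ge1\ge n/\ell$ for $n\le\ell$. Apply Proposition 1 and Corollary 2, with $k\ge\max\{k_0,\gamma/\delta\}$. ∎

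*Proof of Theorem 2.* Given a Turing machine, Theorem 3 and Lemma 1 yield a circuit system. From it we compute $W_k$, $r_1$ and $r_2$ for each $k$.

If the machine halts, Proposition 1 gives $(r_1,r_2)\in\mathcal C(W_k)$ for every $k$. If it does not halt, then $v_n\ge\eta n/L$ for all $n$. Corollary 2 then gives

$$C_{\rm sum}(W_k)=\sup_nM_n(W_k)\le r_1+r_2-1$$

for all large $k$.

For (i), a membership algorithm would let us search for $k$ with $(r_1,r_2)\notin\mathcal C(W_k)$. The search ends exactly when the machine does not halt. This is impossible, since the nonhalting machines are not recursively enumerable.

For (ii), use $C_{\rm sum}(W_k^{\otimes t})=tC_{\rm sum}(W_k)$, and let $\mathcal X_k$ be the input alphabet of $W_k$. Search for $(k,t)$ such that the estimate for $W_k^{\otimes t}$ is below $t(r_1+r_2)-e(|\mathcal X_k|^t)$. There is no such pair if the machine halts. If it does not halt, any large $k$ works once $t>2e(|\mathcal X_k|^t)$. This gives the same contradiction. ∎

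## V. Summary and Discussion

Block expansion enlarges the ID inner bound by an unbounded amount at every block length. No computable choice of block length, and no other computable inner or outer bound, gives the capacity region in general. The obstruction is already present with two receivers and no channel uncertainty.

Our alphabets are large and depend on the instance. We do not exhibit one fixed rational BC whose sum capacity is a noncomputable number. Nor do we settle computability for fixed small alphabets, or for the Gaussian compound channel studied in [1].

## Appendix A: Entropy Estimates for Random Index Sets

Here and in Appendix D, $x\lesssim y$ means $x\le y+O(nk)$, and $x\approx y$ means that both directions hold. The constants depend only on $D$ and $\kappa$. Each argument combines a bounded number of such estimates.

A *random set* is a random subset of $\mathcal I$, with arbitrary dependence on all other variables. For a random set $J$, put

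$$w(J)=\mathbb E\sum_{i\in J}w_i .$$

Let $z_J$ be the sequence $z$ with the entries outside $J$ replaced by blanks, so that $z_J$ determines $J$.

Two observations are used without further comment. A random set has entropy at most $nd$, so inserting or deleting a bounded number of random sets changes an entropy by $O(n)$. Also, if $w(J\triangle J')\approx0$, then $J'$ may replace $J$ as the index set of a sequence of points or lines, at cost $O(nk)$.

Call $z$ *short given $C$* if each $z_i$ has at most $2^{w_i}$ possible values given $C$. In that case $H(z_J|C)\lesssim w(J)$ for every random set $J$.

**Lemma 3.**

*(a) Let $z$ be short given $C$, let $z'$ be a copy of $z$ given $C$, and let $\Delta=\{i:z_i\neq z_i'\}$. Then $H(z_J|C)\lesssim w(J\cap\Delta)$ for every random set $J$.*

*(b) Let $\Delta$ be any random set. Suppose that $H(z_J|C)\lesssim w(J\cap\Delta)$ for every random set $J$, and that $H(z|C)\gtrsim w(\Delta)$. Then, for all random sets $J,J'$,*

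$$H(z_J|C,z_{J'})\approx w\big((J\setminus J')\cap\Delta\big).$$

*(c) For any variables, $H(\xi|C)\le H(\xi|C,\zeta)+H(\xi|C,\zeta')+I(\zeta;\zeta'|C)$.*

*Proof.* (a) Add $I(z_J;z'|C)\le I(z,J;z'|C)\le H(J)$ and $H(z_J|C,z')\lesssim w(J\cap\Delta)$.

(b) We have $w(\Delta)\lesssim H(z_J|C)+H(z_{J^c}|C)$. The assumed bound on the second term gives $H(z_J|C)\approx w(J\cap\Delta)$. Apply this to $J\cup J'$ and to $J'$, and subtract.

(c) Use $I(\xi;\zeta|C)\le I(\xi,\zeta';\zeta|C)\le I(\zeta';\zeta|C)+H(\xi|C,\zeta')$. ∎

## Appendix B: Proof of Lemma 1

A label consists of a pattern $P\in\mathcal D$ and a colour $\mathrm{col}_\omega\in\{1,2,3\}$ for each $\omega\in K$. Label sets not specified below equal $\Lambda$. For each $\omega\in K$, create four *main* circuits:

- one that follows the letters of $\omega$ in their order of action, with $\Lambda_0=\{\omega\in P\}$;
- for each colour $u$, one that follows $\omega$ and then $\omega^{-1}$. It has $\Lambda_0=\{\omega\notin P,\ \mathrm{col}_\omega=u\}$, and the label set $\{\mathrm{col}_\omega\ne u\}$ at the point reached after $\omega$.

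Every occurrence of a letter in a main circuit receives its own type $\tau$.

For each generator $g$, add two *reference* types $[g]$ and $[g^{-1}]$, and the circuit $([g],[g^{-1}])$. For each occurrence $\tau$ of a letter $f$, add a new *sink* type $\tau^\circ$ and the circuits $(\tau,\tau^\circ)$ and $([f],\tau^\circ)$.

The links of the main circuits form disjoint paths. There are no links between these paths and the reference types, and the sinks have no outgoing links. Hence the graph is acyclic and satisfies (U). Number the types in a topological order.

(i) Take an action that passes everywhere. Give each reference or occurrence type the permutation of its letter, and give $\tau^\circ$ the inverse of $\rho_\tau$. Label each point by its true pattern. For each $\omega$, colour the nontrivial cycles of $\omega$ properly with three colours. Every circuit then holds everywhere.

(ii) Take an assignment with $v_n$ violations, and let $g$ act by $\rho_{[g]}$. The added two-step circuits show that each $\rho_\tau$ differs from the permutation of its letter at no more than $3v_n$ points.

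Every prefix of a word acts as a permutation. A union bound therefore gives a constant $L$ with the following property. For all but $Lv_n$ points $x$, all main circuits hold at $x$ and their paths from $x$ follow the action.

At such a point, $\omega\in P(x)$ implies $\omega x=x$. If $\omega\notin P(x)$, then $x$ and $\omega x$ have different colours, so $\omega x\ne x$. Thus the true pattern is $P(x)\in\mathcal D$. ∎

## Appendix C: Proof of Proposition 2

*1) The random coefficients.* Let $(A,p)$ be any pair of random sequences in $\mathbb F_{2^s}^n$, independent of a uniform sequence $F$. Put $O=p+FA$, coordinatewise. We claim that

$$H(O|F)\ge H(A)-n.\tag{6}$$

Let $(A',p')$ be an independent sample of $(A,p)$. Given both pairs, the probability over $F$ that their outputs agree is at most $2^{-s\,d_H(A,A')}$, where $d_H$ is the Hamming distance. Let $P$ be the law of $A$. Two applications of Jensen's inequality give

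$$H(O|F)-H(A)\ \ge\ -\mathbb E\log\frac{\sum_{A'}P(A')2^{-s\,d_H(A,A')}}{P(A)}\ \ge\ -\log\sum_{A'}P(A')\sum_{A}2^{-s\,d_H(A,A')} .$$

The inner sum is at most $(1+(2^s-1)2^{-s})^n\le2^n$, which proves (6).

*2) Removing the auxiliary variables.* In (2), bound the minimum by $\theta I(Q;Y^n)+(1-\theta)I(Q;Z^n)$. With all output entropies conditioned on $F_1^n,F_2^n$, the bracket is at most

$$\theta H(Y^n)+(1-\theta)H(Z^n)+(1-\theta)H(Y^n|Q)+\theta H(Z^n|Q)-H(Y^n|Q,U)-H(Z^n|Q,V)-I(U;V|Q).$$

By (3), and by (6) applied conditionally on $(Q,U,a)$,

$$H(Y^n)\le n(2\bar w+s),\qquad H(Y^n|Q)\le H(a|Q)+ns,\qquad H(Y^n|Q,U)\ge H(A|Q,U)-n .$$

The analogous bounds hold for $Z^n$. Moreover,

$$I(A;B|Q)\le H(A|Q,U)+H(B|Q,V)+I(U;V|Q).$$

Hence, for the law $P$ of $(A,B)$ conditioned on some value of $Q$,

$$nM_n\le n(2s+2\bar w+2)+\Psi,\qquad\Psi=(1-\theta)H(a)+\theta H(b)-I(A;B).$$

*3) Making the answers deterministic.* Let $\mu,\nu$ be the laws of $a,b$ under $P$. Then

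$$\Psi=\mathbb E\log\frac{P(A|a)P(B|b)\mu(a)^\theta\nu(b)^{1-\theta}}{P(A,B)}\le\log\sum_{P(A,B)>0}P(A|a)P(B|b)\mu(a)^\theta\nu(b)^{1-\theta}.$$

Draw a strategy at random, choosing Alice's replies from $P(\cdot|a)$ and, independently, Bob's replies from $P(\cdot|b)$. The last sum is at most the expectation of

$$\Xi=\sum_{(a,b)\text{ winning}}\mu(a)^\theta\nu(b)^{1-\theta}.$$

So some strategy has $\log\Xi\ge\Psi$. Give its winning pairs the law $\mu(a)^\theta\nu(b)^{1-\theta}/\Xi$. Under this new law, Gibbs' inequality yields

$$\begin{aligned}\log\Xi&=H(a,b)+\theta\,\mathbb E\log\mu(a)+(1-\theta)\,\mathbb E\log\nu(b)\\&\le H(a,b)-\theta H(a)-(1-\theta)H(b)\ \le\ \Phi_n(\theta).\qquad∎\end{aligned}$$

## Appendix D: Proof of Lemma 2

By (W1), $a$ and $\hat a$ are short given $b$, while $b$ and $\hat b$ are short given $a$. The hypothesis and Lemma 3(b) give, for all random sets $J,J'$,

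$$H(a_J|b,a_{J'})\approx w(J\setminus J')\approx H(b_J|a,b_{J'}).\tag{7}$$

### 1) Resampling

For a random set $T$, let $b^T$ be a copy of $b$ given $(a,b_{T^c})$. For a random set $R$, let $a^R$ be a copy of $a$ given $(b,a_{R^c})$. The pairs $(a,b^T)$ and $(a^R,b)$ also satisfy (W1). Define the sets of changed answers

$$S(T)=\{i:\hat b_i\ne\hat b^T_i\},\qquad\Gamma(R)=\{j:\hat a_j\ne\hat a^R_j\}.$$

By (7),

$$H(b^T|a,b)\approx H(b|a,b_{T^c})\approx w(T).\tag{8}$$

On the other hand, $H(b^T|b,\hat a_T)\le w(T)$, because $b^T$ agrees with $b$ outside $T$ and its lines pass through the points $\hat a_j$. Hence $I(a;b^T|b,\hat a_T)\approx0$.

For $i\in S(T)$, the point $a_i$ is the intersection of the distinct lines $\hat b_i$ and $\hat b_i^T$. So $a_{S(T)}$ is a function of $(b,b^T)$. This gives the first estimate below, and the second follows by exchanging the players:

$$H(a_{S(T)}|b,\hat a_T)\approx0,\qquad H(b_{\Gamma(R)}|a,\hat b_R)\approx0.\tag{9}$$

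### 2) Conservation of weight

Put $\alpha=S(\mathcal I)$ and $\beta=\Gamma(\mathcal I)$. By Lemma 3(a), for every random set $J$,

$$H(\hat a_J|b)\lesssim w(J\cap\beta),\qquad H(\hat b_J|a)\lesssim w(J\cap\alpha).\tag{10}$$

Equations (7), (9) and (10) give

$$w(\alpha)\lesssim H(\hat a|b)\lesssim w(\beta)\lesssim H(\hat b|a)\lesssim w(\alpha).\tag{11}$$

All these terms therefore agree up to $O(nk)$. By Lemma 3(b),

$$H(\hat a_J|b,\hat a_{J'})\approx w\big((J\setminus J')\cap\beta\big).\tag{12}$$

Now let $T$ be any random set and $S=S(T)$. Then

$$w(S)\lesssim H(\hat a_T|b)\lesssim w(T\cap\beta)\approx H(b_\beta|a,b_{T^c})\lesssim H(\hat b|a,b_{T^c})\lesssim w(S).\tag{13}$$

The five steps use, in order: (7) and (9); (10); (7); (9) with $R=\mathcal I$; and Lemma 3(a). Again all terms agree. Parts (a) and (b) of Lemma 3 now give, for every random set $J$,

$$H(\hat b_J|a,b_{T^c})\approx w(J\cap S).\tag{14}$$

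### 3) Corresponding sets

For random sets $T,S$, write $T\sim S$ if

$$H(a_S|b,\hat a_T)\approx0\quad\text{and}\quad H(\hat a_T|b,a_S)\approx0 .$$

By (7), (9) and (13), $T\sim S(T)$ for every $T$. By (10), $T$ may be replaced with $T\cap\beta$ in this relation, and conversely.

Suppose $T\sim S$ and $T'\sim S'$. Comparing (7) with (12) gives

$$w(S)\approx w(T\cap\beta),\qquad w(S\triangle S')\approx w\big((T\triangle T')\cap\beta\big).\tag{15}$$

We also have

$$T\cup T'\sim S\cup S',\qquad T\cap T'\sim S\cap S'.\tag{16}$$

The first relation is subadditivity. For the second, Lemma 3(c) and (12) give

$$H(a_{S\cap S'}|b,\hat a_{T\cap T'})\lesssim I(\hat a_T;\hat a_{T'}|b,\hat a_{T\cap T'})\approx0 .$$

The reverse estimate follows in the same way from (7).

### 4) The sets are known to Bob

We first treat $\beta$. Since $H(a|\hat b)\le n\bar w$, we have $I(a;b|\hat b)\approx0$. Together with (9) for $R=\mathcal I$, this gives $H(b_\beta|\hat b)\approx0$. The same estimate holds for a copy $\beta'$ of $\beta$ given $b$. By (7) and (11),

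$$w(\beta\cup\beta')\approx H(b_{\beta\cup\beta'}|a)\lesssim H(\hat b|a)\approx w(\beta)=w(\beta').$$

Thus $w(\beta\triangle\beta')\approx0$. Choosing the best value of $\beta'$ for each $b$ gives a function of $b$ within weight $O(nk)$ of $\beta$. From now on $\beta$ denotes this function. All earlier estimates remain valid.

Call a random set *uniform* if it is uniformly distributed and independent of $(a,b)$. Let $T_0$ be uniform, and put $T=T_0\cap\beta$ and $S=S(T)$. Then $w(S)\approx w(T)$ by (13). Since $(b,b^T)$ determines $a_S$, equations (7) and (8) give

$$H(b^T|b)=I(a;b^T|b)+H(b^T|a,b)\gtrsim2w(T)\ge H(b^T|b_{T^c}).$$

Hence $I(b;b^T|b_{T^c})\approx0$. The sequence $\hat b_{S^c}$ is a function of $(b,S)$ and also of $(b^T,S)$. By Lemma 3(c),

$$H(\hat b_{S^c}|b_{T^c})\approx0 .$$

This estimate involves only the law of $(b,T,S)$. It therefore also holds for a copy $S'$ of $S$ given $(b,T_0)$. Taking $J=(S')^c$ in (14) gives $w(S\setminus S')\approx0$, and by symmetry $w(S\triangle S')\approx0$.

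Choosing the best value of $S'$ for each $(b,T_0)$ yields a function $S^*$ such that

$$T_0\sim S^*(b,T_0)\quad\text{for every uniform }T_0.\tag{17}$$

### 5) Dependence on a single index

For each $b$ and $i$, consider the Boolean function $f_i(T)=\mathbf 1\{i\in S^*(b,T)\}$. Let $\varepsilon_{i,r}$ be its Fourier weight at level $r$. If $T$ is uniform and $T'$ is obtained by flipping each index independently with probability $p$, then

$$\mathbb P\{f_i(T)\ne f_i(T')\mid b\}=2\sum_{r\ge1}\big(1-(1-2p)^r\big)\varepsilon_{i,r}.$$

Multiply by $w_i$, sum over $i$ and average over $b$. By (15) and (17), the result is $p\,w(\beta)+O(nk)$. Subtract half of the identity for $p=\frac12$ from the identity for $p=\frac14$. Level one cancels, and each higher level has coefficient $1-2^{1-r}\ge\frac12$. Therefore

$$\mathbb E\sum_iw_i\sum_{r\ge2}\varepsilon_{i,r}\approx0 .$$

We use the FKN theorem [16, Theorem 1.1] in the following form. There is an absolute constant $C_0$ such that a Boolean function with Fourier weight $\varepsilon$ above level one differs from one of

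$$0,\qquad1,\qquad\mathbf 1\{j\in T\},\qquad\mathbf 1\{j\notin T\}$$

on at most a $C_0\varepsilon$ fraction of inputs. We may thus replace every $f_i$ by such a function and retain (17).

Take independent uniform sets $T_1,T_2$, and put $T_3=T_1\triangle T_2$. All three are uniform, and their intersection is empty. By (15)–(17), the intersection of the three sets $S^*(b,T_r)$ has weight $O(nk)$. An index with $f_i=1$ or $f_i=\mathbf 1\{j\notin T\}$ lies in this intersection with probability at least $\frac14$. Such indices therefore have total weight $O(nk)$, and we replace their functions by $0$.

We obtain a partial map $\sigma:\mathcal I\to\mathcal I$, depending only on $b$, such that

$$T\sim\sigma^{-1}(T)\tag{18}$$

for every uniform $T$.

In fact (18) holds for every random set $T$. Take $T_1$ uniform and independent of $(a,b,T)$, and put $T_2=T_1\triangle T$. The sets $T_1,T_2$ and their complements are each uniform. Apply (16) to $T=(T_1\cap T_2^c)\cup(T_1^c\cap T_2)$.

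### 6) The map is injective and preserves types

For each $j$, let

$$u_j=\sum_{i:\sigma(i)=j}w_i-w_j\mathbf 1\{j\in\beta\}.$$

Apply (15) and (18) to $\{j:u_j>0\}$ and to $\{j:u_j<0\}$. This gives $\mathbb E\sum_j|u_j|=O(nk)$. Each $u_j$ is a multiple of $k^2$, so on average only $O(n/k)$ indices have $u_j\neq0$. These indices and their preimages have total weight $O(nk)$.

If $u_j=0$ and $j\notin\beta$, then $j$ has no preimage. If $u_j=0$ and $j\in\beta$, then $j$ has exactly one preimage, because $w_d<2w_1$. That preimage has the same weight as $j$, hence the same type. Call it $\pi(j)$, and leave $\pi$ undefined elsewhere.

Then $\pi$ is a type-preserving partial injection depending only on $b$, and

$$T\sim\pi(T)\quad\text{for every random set }T.\tag{19}$$

### 7) Conclusion

Since $\mathcal I\sim\alpha$ and $\mathcal I\sim\pi(\mathcal I)$, equation (15) gives $w(\alpha\triangle\pi(\mathcal I))\approx0$. Let $R$ be determined by $b$, and put $J=\pi^{-1}(R)$. By (7), (9) and (10),

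$$w(\Gamma(R))\lesssim H(\hat b_R|a)\lesssim w(R\cap\alpha)\approx w(J).$$

By Lemma 3(a), (19) and (7),

$$w(J\cap\Gamma(R))\gtrsim H(\hat a_J|b,a_{R^c})\gtrsim H(a_{\pi(J)}|b,a_{R^c})\approx w(J).$$

Subtracting gives $w(\Gamma(R)\setminus J)=O(nk)$. Every weight is at least $k^2$, which proves (5). ∎

## Appendix E: Proof of Proposition 3

*1) Reduction to Lemma 2.* Take a strategy and a law attaining $\Phi_n(\theta)$. The label sequence has entropy at most $n\log|\Lambda|$. Conditioning on a suitable value of it loses $O(n)$, so we may assume that the labels $\lambda(x)$ are fixed.

We may also assume that the objective is at least $n\bar w-nk(q+1)$. Otherwise the claim follows from $v_n\le n|\mathscr C|$. Lemma 2 then applies with $\kappa=(q+1)/\min\{\theta,1-\theta\}$.

*2) The dependence graph.* For each $b$, define a directed graph on $\mathcal I$. For every link $m_r\to m_{r+1}$ of every circuit, and every $x$ with $\lambda(x)\in\Lambda_r$, draw the arc

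$$\pi(x,m_r)\longrightarrow(x,m_{r+1})$$

whenever $\pi(x,m_r)$ is defined. Arcs increase the type. We count each index among its own ancestors and descendants.

Say that a circuit $c$ is *broken at $x$* if $\lambda(x)\in\Lambda_0$ and $(x,m_1)$ is not an ancestor of $\pi(x,m_h)$. This includes the case where $\pi(x,m_h)$ is undefined.

Choose permutations $\rho_m$ such that $\rho_m(x)=y$ whenever $\pi(y,m)=(x,m)$. By (U), a path from type $m_1$ to type $m_h$ must follow the links of $c$. Hence a circuit that is not broken at $x$ holds at $x$ in this assignment.

There are thus at least $v_n$ broken pairs for every $b$. Fix a circuit $c$ whose expected number of broken points is at least $v_n/|\mathscr C|$.

*3) An order of exposure.* By (U), the index $\pi(x,m_h)$ has at most one ancestor of type $m_1$. Write it as $(\phi(x),m_1)$ when it exists. At a broken point, $\phi(x)\ne x$.

For each $b$ there is a set $\Omega$ of broken points, containing at least a quarter of them, such that $\phi(x)\notin\Omega$ for $x\in\Omega$. To see this, mark all points independently with probability $\frac12$. Keep a broken point $x$ if it is marked and $\phi(x)$ is unmarked or undefined. Each broken point is kept with probability at least $\frac14$.

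Let $G$ be the set of descendants of $\Omega\times\{m_1\}$. Partition $\mathcal I$ into sets $J_1,\dots,J_{2d}$ determined by $b$: first the indices outside $G$, by increasing type, and then those in $G$, by increasing type. Every arc goes from an earlier set to a later one.

Call a field of $a_i$, with $i\in J_t$, *pinned* if the winning conditions make it equal to one of the following:

- the constant zero;
- a field of an answer $\hat a_j$ for which $\pi(j)$ is undefined or lies in $J_1\cup\dots\cup J_{t-1}$.

All $nq$ fields constrained by (W2) are pinned. For $x\in\Omega$, condition (W3) also pins $\chi_c(a_{(x,m_1)})$, since $(x,m_1)\in G$ and $\pi(x,m_h)$ is undefined or outside $G$. These $nq+|\Omega|$ fields are distinct.

*4) The entropy bound.* Fix $t$, and put $R=J_t\cup\dots\cup J_{2d}$. Let $\xi$ list those of the above fields that belong to $J_t$, and let $\xi'$ be the same list for $a^R$. Then $\xi'$ is a copy of $\xi$ given $(b,a_{R^c})$.

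Each answer is used by at most $q+1$ of these fields. By (5), the two lists differ in $O(n/k)$ entries on average. Describing the positions and values of the differences gives

$$H(\xi|b,a_{R^c})=H(\xi|b,a_{R^c},\xi')\le n(q+1)+k\cdot O(n/k)=O(n).$$

Given $b$, each point $a_i$ is determined by its $w_i$-bit abscissa. Therefore

$$H(a_{J_t}|b,a_{R^c})\le w(J_t)-k\,\mathbb E|\xi|+O(n),$$

where $|\xi|$ is the length of the list. Summing over $t$ gives

$$H(a|b)\le n\bar w-k\big(nq+\mathbb E|\Omega|\big)+O(n)\le n\bar w-k\Big(nq+\frac{v_n}{4|\mathscr C|}\Big)+O(n).$$

Together with $H(b|a)\le n\bar w$, this proves the proposition. ∎
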